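\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\s}{\mathbf s}
\newcommand{\bc}{\mathbf c}
\newcommand{\bm}{\mathbf m}
\newcommand{\tG}{\widetilde G}
\newcommand{\tT}{\widetilde T}
\newcommand{\prs}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prp}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Kac--Moody multiple Dirichlet series]{Kac--Moody multiple Dirichlet
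series as Whittaker coefficients of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Eisenstein series on the $n$-fold cover of an arbitrary
simply-laced Kac--Moody group over a number field. They converge in
Godement's range, and their Whittaker coefficients are the Weyl group
multiple Dirichlet series. This proves the Eisenstein conjecture, in that
range, for all infinite simply-laced root systems, including those attached
to the higher moments of quadratic $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $F$ containing the $2n$-th roots of unity, and a
simply-laced root system $\Phi$ of rank $r$, which may be infinite. The
averaging method of Chinta and Gunnells \cite{CG1,CG2}, extended to infinite
root systems by Lee and Zhang \cite{LZ}, produces from these data a Dirichlet
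series $Z$ in $r$ variables with functional equations indexed by the Weyl
group $W$. For finite $\Phi$ these series are explained by the
\emph{Eisenstein conjecture} of \cite{BBCFH}: $Z$ is a Whittaker coefficient
of a Borel Eisenstein series on an $n$-fold metaplectic cover. For proofs, see
\cite{BBF} in type $A$ and \cite{Ch} in general.

The applications that motivate the subject need infinite $\Phi$. The
conjecture has been expected to hold there too, with a Kac--Moody group in
place of a reductive one \cite{PP,DP,DT,PW}, and Patnaik and Pusk\'as
\cite{PP} proved its local counterpart. What has been missing is the
Eisenstein series. Those of Garland \cite{Ga} and their generalizations
\cite{CGLLM} cannot serve: $W$ has no longest element, and so all their
generic Whittaker coefficients vanish \cite{Li,FKP}. Inducing from the
opposite Borel subgroup restores the open cell. But one must then sum over a
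lattice of infinite rank in a unipotent group $N$ that has no Haar measure.
Diaconu and Twiss \cite{DT} single out the lack of an integration theory on
such groups as a serious obstacle.

In this paper we construct the missing series, for every simply-laced $\Phi$
and every $n$. It is a function $E(g,\s)$ on the metaplectic Kac--Moody group,
invariant under an arithmetic subgroup $\Gamma$ and holomorphic for
$\re s_i>2$. Its Whittaker coefficients are integrals over a compact quotient
$[N]$ of $N$, and our main result is that
\[
\int_{[N]}E(ug,\s)\,\psi_{\bm}(u)^{-1}\,du=Z_{\Psi_g}(\s;\bm).
\]
On the right is the Weyl group multiple Dirichlet series with twisting
parameter $\bm$, and $\Psi_g$ is a Jacquet integral at the bad places. Every
such series occurs. The constant term at the identity is an infinite product
of ratios of zeta functions, as anticipated in \cite{DT}, times a factor
coming from the imaginary roots. The precise statements are Theorems
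\ref{thm:conv} and \ref{thm:main}.

For an example, take $n=2$ and $F=\Q(i)$, and let the Dynkin diagram be a star
with $k$ leaves. When $c_1\cdots c_kd$ is squarefree, the coefficient of $Z$
at $(c_1,\dots,c_k,d)$ is a product of quadratic Gauss sums times
$\prs{c_1\cdots c_k}{d}$. Thus $Z$ is a corrected form of
\[
\sum_d\frac{L(s_1-\frac12,\chi_d)\cdots L(s_k-\frac12,\chi_d)}
{|d|^{s_{k+1}-1/2}},
\]
the generating series of the $k$-th moment. The root system is finite for
$k\le3$, affine for $k=4$ and indefinite for $k\ge5$. The theorem applies to
all $k$.

The construction replaces sections of the principal series by measures. We use
a product measure on $N$ whose factors spread out very rapidly as the height
of the root grows. After any translation, it has a density on each
sufficiently deep finite-dimensional quotient of the flag variety, and we sum
this density over the rational points. Passing to a deeper quotient replaces
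an integral by a Riemann sum, and the rapid spreading makes the errors
summable.

We do \emph{not} continue $E$ beyond $\re s_i>2$. The conjectured continuation
of $Z$ to the Tits cone, which is what the moment problem requires, therefore
remains open, and we obtain no new estimate for moments. Also, our inducing
vectors are not spherical at the archimedean places.

We conclude this introduction with the sources of the ideas. The local
computation at the good primes is that of \cite{PP}; it rests on a finiteness
theorem of H\'ebert \cite{He} and involves the correction factor studied in
\cite{MPW}. The flag variety is Kashiwara's thick flag variety \cite{Ka}.
Eisenstein series attached to the opposite Borel subgroup of a loop group were
proposed by Braverman and Kazhdan \cite{BK}, in the function field setting.
Measures on completed loop groups appear as substitutes for functions in the
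work of Pickrell \cite{Pi}, and our flatness condition is of F\o lner type.
Once $E$ is available, the unfolding follows the finite-dimensional pattern of
\cite{BBF,Ch}.

\section{Preliminaries}\label{sec:prelim}

Fix a connected simple graph on $\{1,\dots,r\}$, $r\ge2$, with Cartan matrix
$(a_{ij})$, simple roots $\alpha_i$ and simple reflections $\sigma_i$. Let $S$
be a finite set of places of $F$. We require that it contain the archimedean
places, the ramified places, the divisors of $2n$ and the primes of norm less
than $8r$, and that the ring $\cO$ of $S$-integers be principal. Put
$R=\prod_{v\in S}F_v$ and $|a|=\prod_{v\in S}|a|_v$. Let $\prod_v\psi_v$ be the
standard character of the ad\`eles modulo $F$, and put
$\psi=\prod_{v\in S}\psi_v$.

For $v\notin S$ let $\varpi_v\in\cO$ generate the corresponding prime, of norm
$q_v$. We embed $\mu_n$ in $\C^\times$, and normalize the Hilbert symbol so
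that $(\varpi_v,e)_v=\prs e{\varpi_v}$ for units $e$. Note that $-1$ is an
$n$-th power, so that $(a,a)_v=1$.

Let $\fn=\bigoplus_{j\ge1}\fn_j$ be the positive part of the Kac--Moody
algebra over $\Q$, graded by height. Let $V$ be the sum of the $r$ fundamental
integrable modules, with its standard integral form, highest weight vectors
$\xi_i$ and dual covectors $\xi_i^*$. Put $\xi^*=\sum\xi_i^*$. The map
\begin{equation}\label{eq:inj}
\fn\to V^*,\qquad z\mapsto\xi^*z,
\end{equation}
is injective. Indeed, if $z,z'$ are root vectors for $\alpha,-\alpha$ with
$(z,z')\ne0$, then $\langle\xi_i^*,zz'\xi_i\rangle\ne0$ for every $i$ in the
support of $\alpha$.

Let $G$ be the simply connected minimal Kac--Moody group; we refer to
\cite{Ti,PK,Ma} for its structure. Over a field of characteristic zero it acts
faithfully on $V$. It is generated by elements $x_{\pm i}(a)$, which come from
maps $\varphi_i:\SL_2\to G$, and it is the quotient of the Steinberg group by
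the subgroup generated by the symbols. We call a product of elements
$x_{\pm i}(a)$ a \emph{word}. Write $B=TU$ and $B^-=TU^-$ for the two Borel
subgroups, and put $\Delta_i(g)=\langle\xi_i^*,g\xi_i\rangle$. We have
$G=\bigsqcup_wB^-wU$. The \emph{big cell} $U^-TU$ is the set where no
$\Delta_i$ vanishes, and there the three factors are unique. The $\Delta_i$
are coordinates on $T$.

Pushing out the Steinberg group along the Hilbert symbol gives a central
extension $\tG_v$ of $G(F_v)$ by $\mu_n$, which splits over $U$ and over $U^-$
\cite{PP}. A splitting is unique on any subgroup generated by divisible
groups, and we use these splittings without comment. The usual elements
$h_i(a)\in\tG_v$ satisfy
\begin{equation}\label{eq:torus}
h_i(a)h_i(b)=(a,b)_v\,h_i(ab),\qquad
h_i(a)h_j(b)=(a,b)_v^{a_{ij}}\,h_j(b)h_i(a).
\end{equation}
Put $h(\bc)=h_r(c_r)\cdots h_1(c_1)$.

\begin{lemma}\label{lem:small}
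Let $v$ be a finite place, with maximal ideal $\fp$. Let $J_M\subset\tG_v$ be
generated by the $x_{\pm i}(a)$ with $a\in\fp^M$.
\begin{enumerate}
\item[(a)] Given $g\in\tG_v$ and $M$, we have $g^{-1}J_{M'}g\subset J_M$ for
some $M'$. Hence a small change in the parameters of a word $g$ gives an
element of $gJ_M$.
\item[(b)] For large $M$ we have $J_M\subset U^-h\bigl((1+\fp^M)^r\bigr)U$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) it suffices to conjugate one generator by another. Unless they
commute, both lie in the topological $n$-fold cover of some $\SL_3(F_v)$. There
the subgroup generated by small root elements is open, and the claim follows by
continuity.

For (b), take $M$ so large that $1+\fp^M$ consists of $n$-th powers, and
induct on the length of a word. Suppose that $u^-h(\bc)x_i(a)u'\in J_M$, where
$u'\in U$ has $\alpha_i$-coordinate zero. Then $a\in\fp^M$, because $J_M$ acts
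trivially on $V$ modulo $\fp^M$. Multiply on the right by $x_{-i}(b)$ with
$b\in\fp^M$. Conjugation by $x_{-i}(b)$ keeps $u'$ in $U$. With $e=1+ab$, the
product $x_i(a)x_{-i}(b)$ equals $x_{-i}(b/e)h_i(e)x_i(a/e)$ times a symbol
having $e$ as an entry, and this symbol is trivial.
\end{proof}

Let $\tG_S$ be the product of the $\tG_v$, $v\in S$, with the copies of $\mu_n$
identified, and let $\tT$ be the preimage of $T(R)$. Put
\[
N=\exp\prod_{j\ge1}\fn_j(R),\qquad N^k=\exp\prod_{j\ge k}\fn_j(R).
\]
We write $u_j\in\fn_j(R)$ for the components of $\log u$, and give $N$ the
product topology. The group $U(R)$ maps onto each $N/N^k$. Let
$N_{(i)}\subset N$ be the kernel of the $\alpha_i$-coordinate; it is normalized
by $\varphi_i(\SL_2(R))$.

If $\alpha\ne\alpha_i$ is a positive root, then so is $\sigma_i\alpha$.
Hence $\alpha_i$ accounts for at most half of the height of $\alpha$. Writing
$H^g=g^{-1}Hg$, we deduce that
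\begin{equation}\label{eq:distort}
(N^{2^dk})^g\subset N^k\qquad\text{if $g$ is a word of length $d$.}
\end{equation}
Conjugation by $x_{\pm i}(a)$ respects the splitting on $U\cap N_{(i)}$, by
uniqueness. We may therefore complete $\tG_S$ with respect to the subgroups
$U(R)\cap N^k$. The result is a group
\[
\GG=N\tG_S=\tG_SN,
\]
on which our Eisenstein series will live. Put $X=U^-(R)\backslash\GG$. Its big
cell $X_0=\tT\times N$ is the set where every $\Delta_i$ lies in $R^\times$.
For $t\in\tT$ put $|t|^{\s}=\prod_i|\Delta_i(t)|^{s_i}$.

\begin{lemma}\label{lem:cont}
Let $g(p)$ be a finite product of factors $x_{\pm i}(a(p))$ and $u(p)\in N$,
depending continuously on a parameter $p$. The set of $p$ for which $g(p)$ lies
in the big cell is open, and its coordinates in $\tT\times N$ are continuous
there.
\end{lemma}

\begin{proof}
Each coefficient of $\xi^*g(p)$ is continuous in $p$. By the injectivity of
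\eqref{eq:inj}, each $u_j$ is a polynomial in finitely many coefficients of
$\xi^*u$. So only the component in $\mu_n$ needs an argument. By
\eqref{eq:distort}, it depends on the factors $u(p)$ only modulo some $N^k$.
Using iterated commutators, we may replace these factors by words with
continuous parameters. At the archimedean places the cover is trivial. At a
finite place, if $g(p_0)=u^-tu$, then $g(p)\in u^-tJ_Mu$ near $p_0$ by Lemma
\ref{lem:small}(a). Now apply Lemma \ref{lem:small}(b).
\end{proof}

For $v\notin S$ let $K_v\subset G(F_v)$ be generated by the
$\varphi_i(\SL_2(\cO_v))$. By \cite{PP}, the cover splits over $K_v$, compatibly
with the splittings over $U$ and $U^-$. Every element of $\tG_v$ has the form
\begin{equation}\label{eq:iwasawa}
\zeta\,u^-\,h(\varpi_v^{-\lambda})\,k,\qquad
\zeta\in\mu_n,\quad u^-\in U^-,\quad\lambda\in\Z^r,\quad k\in K_v,
\end{equation}
with $\zeta$ and $\lambda$ unique. We denote them by $\zeta_v(\cdot)$ and
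$\lambda_v(\cdot)$. Put
\[
\Gamma=\{\gamma\in G(F):\gamma\in K_v\text{ for all }v\notin S\}.
\]
Write $\gamma\in\Gamma$ as a word over $F$, and let $\gamma_v$ be the same word
in $\tG_v$. By Hilbert reciprocity, the element
\begin{equation}\label{eq:lift}
\Bigl(\prod_{v\notin S}\zeta_v(\gamma_v)\Bigr)(\gamma_v)_{v\in S}\in\tG_S
\end{equation}
does not depend on the word. In this way we regard $\Gamma$ as a subgroup of
$\GG$. Put $\Gamma^k=\Gamma\cap N^k$, so that $\Gamma^1=\Gamma\cap U(F)$.

Let $\Gamma'$ be generated by the $\varphi_i(\SL_2(\cO))$. Since $\cO$ is
principal, $B(F)\Gamma'$ is stable under left multiplication by each parabolic
subgroup of semisimple rank one containing $B(F)$. It is therefore all of
$G(F)$, and the same holds for $B^-$. Hence $\Gamma$ is generated by $\Gamma'$
and $\Gamma^1$, and
\[
\cR:=(\Gamma\cap B^-)\backslash\Gamma=B^-(F)\backslash G(F).
\]

The image of $\Gamma^j$ in $\fn_j(R)$ is cocompact, as one sees from iterated
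commutators of the $x_i(a)$, $a\in\cO$. It is discrete by the injectivity of
\eqref{eq:inj}, since $\Gamma$ preserves $V(\cO)$. Let $dz_j$ be the Haar
measure on $\fn_j(R)$ for which this image has covolume one. Then
$du=\prod_{j<b}dz_j$ is a Haar measure on $N/N^b$, and $\Gamma^1/\Gamma^b$ is a
cocompact lattice of covolume one. Thus
\[
[N]=\varprojlim_b\ \Gamma^1\backslash N/N^b
\]
is a compact space with an invariant probability measure. For $\bm\in\cO^r$ put
$\psi_{\bm}(u)=\psi(\bm\cdot u_1)$, where $u_1\in\fn_1(R)=R^r$.

\section{The multiple Dirichlet series}\label{sec:mds}

Fix $v\notin S$, and write $\varpi=\varpi_v$ and $q=q_v$. Put
\[
g_k=\sum_{a\in(\cO/\varpi)^\times}\prs a\varpi^k\psi(a/\varpi).
\]
Let $l\in\Z_{\ge0}^r$. For $\lambda\in\Z^r$ put
$\delta=l_i-\sum_ja_{ij}\lambda_j$, and define
\begin{equation}\label{eq:action}
y^\lambda\|\sigma_i=y^\lambda\,
\frac{q^{-1}g_{\delta+1}\,y_i^{\delta+1}(1-y_i^n)
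-(1-q^{-1})\,y_i^{n+n\lfloor\delta/n\rfloor}}{1-q^{-1}y_i^n}.
\end{equation}
Extend this to $\C(y_1,\dots,y_r)$ semilinearly over $\C(y_1^n,\dots,y_r^n)$,
where $\sigma_i$ acts by $y^{n\mu}\mapsto y^{n\sigma_i\mu}$. The result is the
Chinta--Gunnells action of $W$, with the cocycle $-y_i^n$ included
\cite{CG2,LZ,PW}. The function $1\|w$ is a power series vanishing to order at
least $\ell(w)\min_i(l_i+1)$, so that $\sum_w1\|w$ is a formal power series.
For $n=2$, $l=0$ and $g_1=\sqrt q$, the substitution $y_i=\sqrt q\,x_i$ turns it
into the sum $f_0$ of \cite{CG1}.

Put
\begin{equation}\label{eq:Theta}
\Theta(\tau;z)=\Bigl(\sum_{w\in W}\tau^{\ell(w)}\Bigr)
\Biggl(\sum_{w\in W}\ \prod_{\substack{\alpha>0\\w\alpha<0}}
\frac{\tau-z^\alpha}{1-\tau z^\alpha}\Biggr)^{-1}.
\end{equation}
By \cite[\S3]{MPW},
\begin{equation}\label{eq:Theta2}
\Theta(\tau;z)=\mathfrak m(\tau;z)\prod_{\alpha>0\text{ real}}
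\frac{1-\tau z^\alpha}{1-z^\alpha}.
\end{equation}
Here $\mathfrak m\in\Z[\tau][[z]]$ is the \emph{correction factor}. It is
$W$-invariant, is supported on the imaginary cone, and equals $1$ when $\Phi$
is finite.

\begin{lemma}\label{lem:Theta}
For $|\tau|,|z_i|\le1/(8r)$, the function $\Theta$ is holomorphic and
$|\Theta-1|\le32r\max_i|z_i|$.
\end{lemma}

\begin{proof}
Each factor of the product in \eqref{eq:Theta} has modulus at most $1/(3r)$,
and $W$ has at most $r^k$ elements of length $k$. So the second sum is within
$1/2$ of $1$, and $|\Theta|\le3$. Since $\Theta(\tau;0)=1$, the estimate follows
from Schwarz's lemma.
\end{proof}

\begin{defin}\label{def:H}
For $\bc,\bm\in(\cO\setminus0)^r$, the coefficient $H(\bc;\bm)$ is determined
by the following rules.
\begin{enumerate}
\item For each $v\notin S$,
\[
\sum_{\lambda\ge0}H(\varpi^\lambda;\varpi^l)\,q^{-|\lambda|}y^\lambda
=\Theta(q^{-1};y_1^n,\dots,y_r^n)\sum_{w\in W}1\|w .
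\]
\item If $\prod c_i$ and $\prod c_i'$ are coprime, then $H(\bc\bc';\bm)$ equals
\[
H(\bc;\bm)H(\bc';\bm)\prod_i\prs{c_i}{c_i'}\prs{c_i'}{c_i}
\prod_{i<j}\prs{c_i}{c_j'}^{a_{ij}}\prs{c_i'}{c_j}^{a_{ij}} .
\]
\item If $\prod c_i$ and $\prod m_i'$ are coprime, then
$H(\bc;\bm\bm')=H(\bc;\bm)\prod_i\prs{m_i'}{c_i}^{-1}$.
\end{enumerate}
\end{defin}

Let $\cM$ be the finite-dimensional space of functions $\Psi$ on $\tT$ with
\[
\Psi(\zeta h(\epsilon)t)=\zeta\Psi(t)\qquad
\bigl(\zeta\in\mu_n,\ \epsilon\in(\cO^\times R^{\times n})^r\bigr).
\]
The Weyl group multiple Dirichlet series is
\begin{equation}\label{eq:Z}
Z_\Psi(\s;\bm)=\sum_{\bc\in((\cO\setminus0)/\cO^\times)^r}
\frac{H(\bc;\bm)\Psi(h(\bc))}{|c_1|^{s_1}\cdots|c_r|^{s_r}}.
\end{equation}

\begin{remark}
For finite $\Phi$ this is the series of \cite{CG2}. For infinite $\Phi$, the
papers \cite{LZ,PW} put other power series in $y_1^n,\dots,y_r^n$ in place of
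$\Theta$. Residue symbols and $\Psi$ are insensitive to $n$-th powers, so this
only multiplies \eqref{eq:Z} by an explicit Euler product, independent of
$\Psi$ and $\bm$.
\end{remark}

Let $Y_v=U(F_v)/(U(F_v)\cap K_v)$, and let $Y_v(\lambda)$ be the subset on which
$\lambda_v=\lambda$. The following is the local theorem that we quote, written
in our notation. The first statement is H\'ebert's \cite{He}. The second is the
Casselman--Shalika formula of Patnaik and Pusk\'as \cite{PP}, which includes
the case of the trivial cover.

\begin{theorem}[\cite{He,PP}]\label{thm:local}
Each $Y_v(\lambda)$ is finite. The sums
\[
W_v(\lambda;\bm)=\sum_{u\in Y_v(\lambda)}\zeta_v(u)\,\psi_v(-\bm\cdot u_1)
\]
satisfy $W_v(\lambda;\varpi^l)=H(\varpi^\lambda;\varpi^l)$.
\end{theorem}

\begin{example}
Let $e$ be a unit and $k\ge1$. The relation
$x_i(a)\in x_{-i}(a^{-1})h_i(a)K_v$, for $a=e\varpi^{-k}$, gives
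$\zeta_v(x_i(a))=\prs e\varpi^k$. The part of the generating function that
involves $y_i$ alone is therefore
\[
1+(1-q^{-1})\sum_{1\le j\le l_i/n}y_i^{nj}+q^{-1}g_{l_i+1}\,y_i^{l_i+1}
=\frac{1-q^{-1}y_i^n}{1-y_i^n}\,(1+1\|\sigma_i).
\]
This fixes the normalization of the Gauss sums in \eqref{eq:action}.
\end{example}

We now pass to the global sums. An element of $\Gamma$ in the big cell has the
form
\begin{equation}\label{eq:kappa}
\gamma=\kappa\,u^-h(\bc)\,x,\qquad
\kappa\in\mu_n,\quad\bc\in(\cO\setminus0)^r,\quad x\in U(F).
\end{equation}
The map $\gamma\mapsto x$ identifies the big cell of $\cR$ with $U(F)$. The
vector $\bc=\bc(x)$ is determined by $x$ up to units, and
$\operatorname{ord}_v\bc=\lambda_v(x)$. Every $\bc$ occurs: take
$\gamma=\prod_i\varphi_i(\gamma_i)$, where $\gamma_i$ has upper left entry
$c_i$.

\begin{prp}\label{prp:global}
\begin{enumerate}
\item[(a)] The map $U(F)/\Gamma^1\to\prod'_{v\notin S}Y_v$ is a bijection.
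\item[(b)] The series $\sum_{x\in U(F)/\Gamma^1}\prod_i|c_i(x)|^{-s_i}$
converges absolutely if all $\re s_i>2$.
\item[(c)] For $\bc,\bm\in(\cO\setminus0)^r$ we have
\begin{equation}\label{eq:Hsum}
H(\bc;\bm)=\sum_{x\in U(F)/\Gamma^1,\ \bc(x)=\bc}\kappa\,\psi_{\bm}(x).
\end{equation}
\item[(d)] If we define $H(\bc;0)$ by \eqref{eq:Hsum}, then
$Z_\Psi(\s;0)=\Psi(1)C(\s)$, where
\[
C(\s)=\prod_{v\notin S}
\Theta\bigl(q_v^{-1};q_v^{n(1-s_1)},\dots,q_v^{n(1-s_r)}\bigr).
\]
\end{enumerate}
\end{prp}

\begin{proof}
(a) Injectivity follows from the definition of $\Gamma$. Given elements of
$U(F_v)$ at finitely many places, write them as products of positive root
elements along a common sequence of roots. Approximate the parameters by
elements of $F$ that are integral at the remaining places outside $S$. By Lemma
\ref{lem:small}(a), the resulting element of $U(F)$ has the prescribed classes.

(b) Since $Y_v(\lambda)$ is finite, $W_v(\lambda;0)=W_v(\lambda;\varpi^l)$ when
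all the $l_i$ are large. As $\min l_i\to\infty$, only $w=1$ contributes to a
given coefficient of $\sum_w1\|w$. Hence
\begin{equation}\label{eq:GK}
\sum_\lambda W_v(\lambda;0)\,q^{-|\lambda|}y^\lambda
=\Theta(q^{-1};y_1^n,\dots,y_r^n).
\end{equation}
For the trivial cover, $W_v(\lambda;0)$ is the cardinality of $Y_v(\lambda)$. So
by (a) the series in question is
$\prod_v\Theta(q_v^{-1};q_v^{1-s_1},\dots,q_v^{1-s_r})$. It converges by Lemma
\ref{lem:Theta}, because $q_v\ge8r$.

(c) At a place $v$ write $c_i=e_i\varpi^{\lambda_i}$ with $e_i$ a unit. By
\eqref{eq:torus}, $h(\bc)=\eta_v(\bc)h(\mathbf e)h(\varpi^\lambda)$ in $\tG_v$,
where
\[
\eta_v(\bc)=\prod_i\prs{e_i}\varpi^{\lambda_i}
\prod_{i<j}\prs{e_i}\varpi^{a_{ij}\lambda_j}.
\]
Therefore \eqref{eq:lift} gives $\kappa=\prod_{v\notin S}\eta_v(\bc)\zeta_v(x)$.
Also $\psi_{\bm}(x)=\prod_{v\notin S}\psi_v(-\bm\cdot x_1)$. By (a), the right
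side of \eqref{eq:Hsum} equals
\begin{equation}\label{eq:factor}
\prod_{v\notin S}\eta_v(\bc)\,W_v(\operatorname{ord}_v\bc;\bm).
\end{equation}
Rule (1) of Definition \ref{def:H} holds for \eqref{eq:factor} by Theorem
\ref{thm:local}, and rule (2) holds by the formula for $\eta_v$.

For rule (3), let $e_1,\dots,e_r$ be units at $v$. The automorphism
$x_{\pm i}(a)\mapsto x_{\pm i}(e_i^{\pm1}a)$ of $\tG_v$ preserves $U$, $U^-$ and
$K_v$. It sends $h_i(a)$ to $(a,e_i)_v^{-1}h_i(a)$ and fixes $\mu_n$. So it
permutes $Y_v(\lambda)$, multiplying $\zeta_v$ by
$\prod_i\prs{e_i}\varpi^{\lambda_i}$. Thus
$W_v(\lambda;\bm\mathbf e)=W_v(\lambda;\bm)\prod_i\prs{e_i}\varpi^{-\lambda_i}$,
as required.

(d) By \eqref{eq:GK}, the product \eqref{eq:factor} with $\bm=0$ vanishes unless
the $c_i$ are $n$-th powers up to units. If they are $n$-th powers, then
$\eta_v(\bc)=1$ and $\Psi(h(\bc))=\Psi(1)$.
\end{proof}

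\section{Flat measures on the unipotent group}\label{sec:flat}

Choose compact sets $D_j\subset\fn_j(R)$, containing $0$, whose translates by
the image of $\Gamma^j$ cover $\fn_j(R)$. Put
\[
\Omega_k=\{u\in N^k:u_j\in D_j\text{ for all }j\}.
\]
Left multiplication by $\gamma\in N^j$ adds $\gamma_j$ to the $j$-th coordinate
and fixes the lower ones. Conjugating $\gamma$ by $N$ does not change
$\gamma_j$. Reducing one coordinate at a time, we obtain
\begin{equation}\label{eq:reduce}
N^k=(\Gamma^k)^u\,N^b\,\Omega_k\qquad(u\in N,\ b\ge k).
\end{equation}

Let $Q_j\subset N/N^{j+1}$ be the union of the images of the sets
$(\Omega_{2^d})^g$, where $g$ runs over words of length $d\le j$ whose
parameters satisfy $|a|_v\le j$ for all $v\in S$. This makes sense by
\eqref{eq:distort}, and $Q_j$ is compact. Call a compact set $Q\subset N$
containing $1$ \emph{tame} if its image lies in $Q_j$ for all large $j$. Finite
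unions of tame sets are tame. So is the union of the $(\Omega_{2^d})^g$ over a
compact family of words of length $d$.

Let $\theta_j\ge0$ be continuous compactly supported functions on $\fn_j(R)$,
each of integral one. For $x,y\in N$, the difference $(xy)_j-x_j$ depends only
on $x_1,\dots,x_{j-1}$ and on $y$ modulo $N^{j+1}$. Therefore the set
\begin{equation}\label{eq:P}
P_j=\{(xy)_j-(xy')_j:\ x_i\in\supp\theta_i\text{ for }i<j,\
y,y'\in Q_j^{-1}Q_j\}
\end{equation}
is compact, and depends only on $\theta_1,\dots,\theta_{j-1}$. Let
$\theta_j^+(z)$ and $\theta_j^-(z)$ be the maximum and minimum of $\theta_j$ on
$z+P_j$.

\begin{defin}
The probability measure $\nu=\prod_j\theta_j(z_j)\,dz_j$ on $N$ is \emph{flat}
if $\int(\theta_j^+-\theta_j^-)\,dz_j\le2^{-j}$ for all large $j$.
\end{defin}

Flat measures exist, and any finite number of the $\theta_j$ may be prescribed.
Indeed, once $P_j$ is known, take for $\theta_j$ a normalized dilate of any bump
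function, by a scalar that is large enough at each place of $S$.

Fix a flat $\nu$. Its support $\Sigma$ is compact, and its image on $N/N^b$ has
density $\phi_b(u)=\prod_{j<b}\theta_j(u_j)$.

Call a subgroup $H\subset N$ \emph{algebraic} if it contains some $N^k$ and is
the exponential of an $R$-subalgebra. Fix such an $H$ and a Haar measure on
$H/N^k$. Multiplying by the $dz_j$ gives a Haar measure on every $H/N^b$ with
$b\ge k$. Let $L\subset H$ be a closed cocompact subgroup containing some
$N^b$. Give $L/N^b$ the Haar measure for which $L\backslash H$ has volume one,
and put
\[
\rho_L(x)=\int_{L/N^b}\phi_b(xl)\,dl .
\]
This does not depend on $b$. All the groups concerned are nilpotent, and so
unimodular.

\begin{prp}\label{prp:riemann}
Let $Q$ be tame. There are constants $A$ and $a_0$ with the following property.
Suppose that $L'\subset L\subset H$ are as above, that $a\ge a_0$, and that
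\[
H=L'(H\cap Q),\qquad L=L'(L\cap Q\cap N^a).
\]
Then $|\rho_L(x)-\rho_{L'}(x)|\le A\,2^{-a}$ for all $x\in N$. The constants
are uniform when $H/N^k$ and its Haar measure vary in a compact continuous
family.
\end{prp}

\begin{proof}
Enlarge finitely many $Q_j$, so that $Q$ maps into $Q_j$ for every $j$. This
does not affect flatness. Take $b>a$ with $N^b\subset L'$, and put
\[
\Xi(y)=\prod_{j<a}\theta_j^+(y_j)\,
\Bigl(\prod_{a\le j<b}\theta_j^+(y_j)-\prod_{a\le j<b}\theta_j^-(y_j)\Bigr).
\]
We claim that
\begin{equation}\label{eq:osc}
|\phi_b(xh)-\phi_b(x)|\le\Xi(xy)\qquad(x\in N,\ h\in Q\cap N^a,\ y\in Q).
\end{equation}
We may assume that $\phi_b$ is nonzero at $x$ or at $xh$. The three points $x$,
$xh$, $xy$ are right translates of that point by elements of $Q^{-1}Q$. So by
\eqref{eq:P} their $j$-th coordinates differ by elements of $P_j$, for all
$j<b$. Moreover $x$ and $xh$ have the same coordinates for $j<a$. This proves
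\eqref{eq:osc}.

The number $\rho_L(x)$ is an average of the integrals
$\int_{L'/N^b}\phi_b(xlh)\,dl$ over representatives $h\in Q\cap N^a$ of
$L'\backslash L$. Apply \eqref{eq:osc} at $xl$, and average over
representatives $y\in Q$ of $L'\backslash H$. We get
\[
|\rho_L(x)-\rho_{L'}(x)|\le\int_{H/N^b}\Xi(xh)\,dh .
\]
Suppose that $a\ge k$, and integrate first over $N^k/N^b$. On a coset of this
group the coordinates with $k\le j<b$ are free, and the measure is $\prod dz_j$.
By flatness, $\int\theta_j^+\le1+2^{-j}$ and $\int\theta_j^-\ge1-2^{-j}$ for
large $j$. So for large $a$ the integral is
\[
\ll2^{-a}\int_{H/N^k}\prod_{j<k}\theta_j^+\bigl((xh)_j\bigr)\,dh ,
\]
with a constant independent of $b$. The last integrand comes from a fixed bounded
function of compact support on $N/N^k$. Its integral is bounded uniformly in
$x$, and also in $H$ within a compact family.
\end{proof}

\section{Definition of the Eisenstein series}\label{sec:def}

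Let $H$ be algebraic. Then $X_0/H=\tT\times N/H$ is finite-dimensional. Fix a
Haar measure $dt$ on $\tT$. To an $N$-invariant measure $\omega$ on $N/H$ we
attach the measure
\[
[\omega]=\prod_i|\Delta_i(t)|^2\,dt\otimes\omega\qquad\text{on }X_0/H.
\]

Call $H\subset N$ \emph{rational} if it is a $\Gamma$-conjugate of some $N^k$.
Choose $b$ with $N^b\subset H$. Then $\Gamma\cap H$ has cocompact image in
$H/N^b$. Give $N/N^b$ and $H/N^b$ the Haar measures for which their lattices
have covolume one, and let $\omega_H$ be the quotient measure on $N/H$. It does
not depend on $b$, by the multiplicativity of covolumes.

\begin{lemma}\label{lem:transport}
Let $g\in\GG$, and let $H$ be an algebraic subgroup of $N^k$, with $k$ large in
terms of $g$.
\begin{enumerate}
\item[(a)] For each invariant measure $\omega$ on $N/H$ there is a unique
invariant measure $\omega^g$ on $N/H^g$ such that $x\mapsto xg$ carries
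$[\omega]$ to $[\omega^g]$, on the set where $x$ and $xg$ both lie in $X_0$.
\item[(b)] For sufficiently deep $H$ we have $(\omega^g)^{g'}=\omega^{gg'}$.
Suppose that $H'$ is normal in $H$ and that $\omega'=\omega\otimes\mu$, with
$\mu$ a Haar measure on $H/H'$. Then $\omega'^g=\omega^g\otimes\mu^g$, where
$\mu^g$ is the conjugate of $\mu$.
\item[(c)] If $g\in\Gamma$ and $H$ is rational, then
$(\omega_H)^g=\omega_{H^g}$.
\item[(d)] If $g=g(p)$ is as in Lemma \ref{lem:cont}, then $H^g$ and $\omega^g$
vary continuously with $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g\in N$, the map is conjugation by $g$ followed by a left translation of
$N/H^g$. So $\omega^g$ is the conjugate of $\omega$.

Next let $g$ lie over
$\varphi_i\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta
\end{smallmatrix}\right)$, and let $H\subset N_{(i)}$. Write a point of $X_0/H$
as $t\,x_i(a)\,u$ with $u\in N_{(i)}/H$, so that $\omega=da\otimes\omega_i$.
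Put $e=\alpha+a\gamma$. Up to a root of unity in $t$, translation by $g$ is
\[
(t,a,u)\longmapsto\bigl(t\,h_i(e),\ (\beta+a\delta)/e,\ g^{-1}ug\bigr).
\]
The derivative of $(\beta+a\delta)/e$ with respect to $a$ is $e^{-2}$, so
$\prod_j|\Delta_j(t)|^2\,dt\,da$ is preserved. Thus $\omega^g$ is the product of
$da$ and the conjugate of $\omega_i$.

A general $g$ is a product of elements of these two kinds. Choose $k$ so that
all the intermediate conjugates of $H$ lie in $N^2$. The points for which some
intermediate translate leaves $X_0$ lie in the zero set of a nonzero polynomial
at some place of $S$, and so form a null set. This proves (a). Part (b) follows
from uniqueness, and from the fact that translation by $g$ intertwines the
actions of $H$ and $H^g$.

It suffices to prove (c) for the generators of $\Gamma$. For $g\in\Gamma^1$ it
is clear. For $g\in\varphi_i(\SL_2(\cO))$, normalize $da$ so that $\cO$ has
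covolume one. Then $\omega_i$ is the quotient of the measures for which
$\Gamma\cap N_{(i)}$ and $\Gamma\cap H$ have covolume one, computed modulo any
deep rational subgroup that is normal in $N_{(i)}$. Conjugation by $g$ preserves
this description.

Finally, each of the two steps moves $H$ and its measure by an automorphism of
a fixed finite-dimensional group, and this automorphism depends continuously on
the parameters. In the first step the group is $N/N^b$. In the second it is the
quotient of $N_{(i)}$ by the roots whose height outside $\alpha_i$ is at least
$b$. This gives (d).
\end{proof}

Fix $\Psi\in\cM$. Our inducing vector is the measure
\begin{equation}\label{eq:vector}
\mathbf f=\Psi(t)\prod_i|\Delta_i(t)|^{2-s_i}\,dt\otimes\nu
\end{equation}
on $X_0\subset X$. Let $g\in\GG$, and let $H$ be rational and deep in terms of
$g$. The image of $\nu$ on $N/H^g$ has a continuous, compactly supported density
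with respect to $(\omega_H)^g$, namely
\[
\phi_{H,g}(u)=\int_{H^g/N^b}\phi_b(uh)\,dh,\qquad
\text{where }du=(\omega_H)^g\otimes dh .
\]
Define a function on $X/H$ by
\[
f_H^g(x)=\begin{cases}
\Psi(t)\,|t|^{-\s}\,\phi_{H,g}(u)&\text{if }xg=(t,u)\in X_0,\\
0&\text{if }xg\notin X_0.
\end{cases}
\]
It is left invariant under $\Gamma\cap B^-$, since that group is generated by
unipotent elements and by the $h(\epsilon)$ with $\epsilon\in(\cO^\times)^r$. By
Lemma \ref{lem:transport}(b),(c),
\begin{equation}\label{eq:shift}
f_H^{\gamma g}(x)=f_{H^\gamma}^g(x\gamma)\qquad(\gamma\in\Gamma)
\end{equation}
for sufficiently deep $H$.

\begin{defin}\label{def:E}
Put
\[
E_H(g,\s)=\sum_{\delta\in\cR/(\Gamma\cap H)}f_H^g(\delta).
\]
The \emph{Eisenstein series} attached to $\Psi$ and $\nu$ is
\[
E(g,\s)=\lim_{k\to\infty}E_{N^k}(g,\s).
\]
\end{defin}

We abbreviate $E_{N^k}$ and $f^g_{N^k}$ to $E_k$ and $f_k^g$. If $\Phi$ is
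finite, then $N^k$ is trivial for large $k$. In that case $E$ is the usual
series $\sum_\delta f(\delta g)$, for a section $f$ supported in the big cell.

\section{Convergence and Whittaker coefficients}\label{sec:main}

By a \emph{family} we mean a map $p\mapsto g(p)=u(p)g_0(p)$ from a compact space
to $\GG$, where $u(p)\in N$ is continuous and $g_0(p)$ is a word of fixed shape
with continuous parameters. Every element of $\GG$ belongs to a family.
Throughout this section $\s$ ranges over a compact subset of the region
$\re s_i>2$.

\begin{lemma}\label{lem:majorant}
Fix a family, and let $k$ be large. There is a summable function $M$ on
$\cR/\Gamma^k$ with the following property. If $g$ is in the family and
$\delta g=(t,u)$ with $u\in\Sigma\,(N^k)^g$, then
$|t|^{-\re\s}\le M(\delta)$. Moreover, the numbers $|\Delta_i(t)|_v$ are then
bounded below in terms of $\delta$.
\end{lemma}

\begin{proof}
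Every $x\in X$ has a translate $x\gamma\in X_0$ with $\gamma\in\Gamma$. Indeed,
the words applied to $\xi_i$ span the $i$-th fundamental module. So for a word
$\gamma$ of a sufficiently long shape, each $\Delta_i(x\gamma)$ is a nonzero
polynomial in the parameters at each place of $S$. We choose integer parameters
at which none of these vanishes.

By Lemma \ref{lem:cont} and compactness, there are a finite set
$\mathcal F\subset\Gamma$ and a compact set
$\Sigma_T\times\Sigma_N\subset X_0$ with the following property: for each
$u\in\Sigma$ and each $g$ in the family, some $\gamma\in\mathcal F$ satisfies
$ug^{-1}\gamma\in\Sigma_T\times\Sigma_N$. Take $k$ so large that
$H_\gamma=(N^k)^\gamma$ lies in $N$ for all $\gamma\in\mathcal F$.

Let $\delta$ be as in the statement. For some $\gamma\in\mathcal F$ we have
$\delta\gamma\in t\Sigma_T\times\Sigma_NH_\gamma$. Write $\delta\gamma$ in the
form \eqref{eq:kappa}. Then $|c_i|_v\asymp|\Delta_i(t)|_v$ for all $i$ and all
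$v\in S$, which gives the last assertion. Also $x\in\Sigma_NH_\gamma$. For fixed
$\gamma$, the map $\delta\mapsto x$ is injective from classes modulo $\Gamma^k$
to $U(F)/(\Gamma\cap H_\gamma)$.

We claim that each coset $x\Gamma^1$ contains a bounded number of classes modulo
$\Gamma\cap H_\gamma$ that lie in $\Sigma_NH_\gamma$. Choose $b$ with
$N^b\subset H_\gamma$, and work in $N/N^b$. We may take $x$ in a fixed compact
set. If $x\gamma'\in\Sigma_NH_\gamma$ with $\gamma'\in\Gamma^1$, then $\gamma'$
lies in a fixed compact set times $H_\gamma$. Since $\Gamma\cap H_\gamma$ is
cocompact in $H_\gamma/N^b$, we may take $\gamma'$ itself in a fixed compact
set. The claim follows from the discreteness of $\Gamma^1/\Gamma^b$.

The lemma now follows from Proposition \ref{prp:global}(b).
\end{proof}

\begin{theorem}\label{thm:conv}
Let $\re s_i>2$ for all $i$. The sums $E_k(g,\s)$ converge absolutely for large
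$k$, and the limit $E(g,\s)$ exists for every $g\in\GG$. The limit is uniform
on families and on cosets $Ng$. The function $E$ is holomorphic in $\s$, is
continuous on every family, and satisfies
\[
E(\zeta\gamma g,\s)=\zeta E(g,\s)\qquad(\zeta\in\mu_n,\ \gamma\in\Gamma).
\]
\end{theorem}

\begin{proof}
Fix a family and a large $k$. By Lemma \ref{lem:transport}(d), the function
$\phi_{N^k,g}(u)$ is bounded and jointly continuous in $u$ and $p$. So Lemma
\ref{lem:majorant} gives a summable majorant for $E_k$. Each term is continuous
in $p$, by Lemma \ref{lem:cont} and the last assertion of Lemma
\ref{lem:majorant}. Hence $E_k$ is continuous on the family and holomorphic
in $\s$.

Now fix a large $k_0$, and put $H_0=(N^{k_0})^g$. Give $H_0$ the Haar measure
used to define $\phi_{N^{k_0},g}$. Let $H$ be a rational normal subgroup of
$N^{k_0}$, and put $L_H=(\Gamma^{k_0}H)^g$. This is a closed cocompact subgroup
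of $H_0$. Give it the product of counting measure on
$\Gamma^{k_0}/(\Gamma\cap H)$ and the measure on $H^g$ used to define
$\phi_{H,g}$. By Lemma \ref{lem:transport}(b) and the definition of
$\omega_H$, the quotient $L_H\backslash H_0$ then has volume one. Since
$\Gamma^{k_0}$ acts freely on the set of $\delta\in\cR$ with $\delta g\in X_0$,
we get
\begin{equation}\label{eq:regroup}
E_H(g,\s)=\sum_{\substack{\delta\in\cR/\Gamma^{k_0}\\\delta g=(t,u)\in X_0}}
\Psi(t)\,|t|^{-\s}\rho_{L_H}(u).
\end{equation}
All the functions $\rho_{L_H}$ are supported in $\Sigma H_0$. So Lemma
\ref{lem:majorant}, applied with $k_0$, gives
\begin{equation}\label{eq:compare}
|E_H(g,\s)-E_{H'}(g,\s)|\ll\sup|\rho_{L_H}-\rho_{L_{H'}}|,
\end{equation}
with a constant independent of $H$ and $H'$.

Take first $H=N^k$ and $H'=N^{k'}$ with $k'\ge k$. Write $g=ug_0$, where $g_0$
has length $d$. By \eqref{eq:reduce},
\[
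H_0=L_{H'}\,(\Omega_{k_0})^{g_0},\qquad L_H=L_{H'}\,(\Omega_k)^{g_0}.
\]
As $g$ runs over the family, the sets $(\Omega_k)^{g_0}$ with $k\ge k_0$ lie in
one tame set. By \eqref{eq:distort}, $(\Omega_k)^{g_0}\subset N^a$ with
$a=\lfloor k/2^d\rfloor$. Proposition \ref{prp:riemann} and \eqref{eq:compare}
now give
\[
|E_k(g,\s)-E_{k'}(g,\s)|\ll2^{-k/2^d}.
\]
So the limit exists uniformly on the family, and is continuous and holomorphic.
The value $E_k(ug,\s)$ depends only on the class of $u$ in
$\Gamma^1\backslash N/N^k$, and every such class meets the compact set
$\Omega_1$. So the convergence is uniform on $Ng$ as well.

It remains to prove invariance; the assertion about $\zeta$ is clear. Fix $g$
and $\gamma\in\Gamma$, and choose $k_0$ so large that $N^{k_0}\subset N^\gamma$.
For large $k$, the group $H=(N^k)^\gamma$ is a rational normal subgroup of
$N^{k_0}$, and $E_k(\gamma g,\s)=E_H(g,\s)$ by \eqref{eq:shift}. Let
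$H'=N^{k'}\subset H$. Write $\gamma g=u'g_1$, with $u'\in N$ and $g_1$ a word of
length $d_1$. By \eqref{eq:reduce} we have $L_H=L_{H'}(\Omega_k)^{g_1}$. Apply
Proposition \ref{prp:riemann} to the union of the tame sets belonging to $g_0$
and $g_1$. This gives
\[
|E_k(\gamma g,\s)-E_{k'}(g,\s)|\ll2^{-k/2^{d_1}}.
\]
Let $k'\to\infty$, and then $k\to\infty$.
\end{proof}

\begin{remark}
As in finite type, $E$ is an intertwining operator. Let $g\mathbf f$ be the
image of the measure \eqref{eq:vector} under $x\mapsto xg^{-1}$. Let $I(\s)$ be
the span of these translates, as $g$, $\Psi$ and the flat measure $\nu$ vary.
By Lemma \ref{lem:transport}(a), $f_H^g$ is the density of $g\mathbf f$ on
$X_0/H$ with respect to $[\omega_H]$. It is continuous there, because the ratios
$\Delta_i(x)/\Delta_i(xg)$ are bounded on its support. By \eqref{eq:shift} the
same holds on each $\Gamma$-translate of $X_0$, once $H$ is deep enough. The
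proof of Lemma \ref{lem:majorant} shows that finitely many of these translates
cover the support. So a linear relation among the measures $g\mathbf f$ implies
the same relation among the functions $f_k^g$ for large $k$. Therefore
$g\mathbf f\mapsto E(g,\s)$ is a $\Gamma$-invariant linear functional on the
principal series $I(\s)$.
\end{remark}

By Theorem \ref{thm:conv}, the map $u\mapsto E(ug,\s)$ is a continuous function
on $[N]$. We can now compute its Fourier coefficients.

\begin{theorem}\label{thm:main}
Let $\re s_i>2$ for all $i$, and let $\bm\in(\cO\setminus0)^r$.
\begin{enumerate}
\item[(a)] Let $g\in\GG$. For large $k$, the Jacquet integral
\[
\Psi_g(t)=|t|^{\s}\int_{N/N^k}f_k^g(tu)\,\psi_{\bm}(u)^{-1}\,du
\]
converges absolutely, is independent of $k$, and defines an element of $\cM$.
We have
\[
\int_{[N]}E(ug,\s)\,\psi_{\bm}(u)^{-1}\,du=Z_{\Psi_g}(\s;\bm).
\]
\item[(b)] In particular,
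\[
\int_{[N]}E(u,\s)\,\psi_{\bm}(u)^{-1}\,du
=Z_\Psi(\s;\bm)\int_{R^r}\theta_1(z)\,\psi(-\bm\cdot z)\,dz .
\]
The last factor does not depend on $\s$, and is nonzero for suitable $\nu$. So
every series $Z_\Psi(\s;\bm)$ is a Whittaker coefficient of an Eisenstein
series.
\item[(c)] The constant term at the identity is
$\int_{[N]}E(u,\s)\,du=\Psi(1)C(\s)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By uniform convergence it is enough to prove these formulas with $E_k$ in place
of $E$, for all large $k$. Since $N$ normalizes $N^k$ and preserves
$\omega_{N^k}$, we have
\[
E_k(ug,\s)=\sum_{\delta\in\cR/\Gamma^k}f_k^g(\delta u).
\]
By Lemma \ref{lem:majorant}, the sum of the absolute values is bounded in $u$.
We may therefore integrate over $\Gamma^1\backslash N/N^k$ one $\Gamma^1$-orbit
of $\cR$ at a time.

Consider first an orbit in the big cell, represented by \eqref{eq:kappa}. Its
stabilizer is trivial, so it contributes
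\begin{equation}\label{eq:unfold}
\kappa\int_{N/N^k}f_k^g\bigl(h(\bc)xu\bigr)\,\psi_{\bm}(u)^{-1}\,du
=\kappa\,\psi_{\bm}(x)\,\Psi_g(h(\bc))\prod_i|c_i|^{-s_i}.
\end{equation}
In particular the integral $\Psi_g(h(\bc))$ converges absolutely. Every $\bc$
occurs, and $\cO\setminus0$ maps onto $R^\times/R^{\times n}$. The left
equivariance of $f_k^g$ then shows that $\Psi_g(t)$ converges for all $t$, and
that $\Psi_g\in\cM$. It is independent of $k$, because $f_k^g$ is the integral
of $f_{k+1}^g$ over $N^k/N^{k+1}$ by Lemma \ref{lem:transport}(b). By
Proposition \ref{prp:global}(c), the sum of \eqref{eq:unfold} over
$x\in U(F)/\Gamma^1$ is $Z_{\Psi_g}(\s;\bm)$.

Now consider the orbit of $\delta\in B^-(F)wx$, where $w\ne1$ and $x\in U(F)$.
The stabilizer of its flag in $U$ is the finite-dimensional group
$(U\cap w^{-1}U^-w)^x$. Let $U_\delta$ be the image in $N/N^k$ of the
$R$-points of this group, and let $\Gamma_\delta\subset U_\delta$ be the image
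of its intersection with $\Gamma^1$. The orbit contributes the absolutely
convergent integral
\[
\int_{\Gamma_\delta\backslash N/N^k}f_k^g(\delta u)\,\psi_{\bm}(u)^{-1}\,du .
\]
By the uniqueness of splittings, $u\mapsto f_k^g(\delta u)$ is left invariant
under $U_\delta$. Unless this function vanishes almost everywhere,
$\Gamma_\delta\backslash U_\delta$ must have finite volume. Choose $i$ with
$w\alpha_i<0$. Then $U_\delta$ contains the image of $x_i(R)^x$, on which
$\psi_{\bm}$ is nontrivial because $m_i\ne0$. So the integral over
$\Gamma_\delta\backslash U_\delta$ vanishes. This proves (a).

For $g=1$ we have $f_k^1(tu)=\Psi(t)|t|^{-\s}\phi_k(u)$, which gives (b). Since
$f_k^1$ is supported in the big cell, the computation \eqref{eq:unfold} accounts
for the whole integral when $\bm=0$ as well. Part (c) now follows from
Proposition \ref{prp:global}(d).
\end{proof}

To make the constant term explicit, put $\alpha(\s-1)=\sum k_i(s_i-1)$ for
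$\alpha=\sum k_i\alpha_i$. Let $\zeta^S$ be the zeta function of $F$ with the
places of $S$ removed. By \eqref{eq:Theta2},
\[
C(\s)=\prod_{v\notin S}\mathfrak m\bigl(q_v^{-1};q_v^{n(1-\s)}\bigr)
\prod_{\alpha>0\text{ real}}
\frac{\zeta^S\bigl(n\alpha(\s-1)\bigr)}{\zeta^S\bigl(n\alpha(\s-1)+1\bigr)}.
\]
The quotient $Z_\Psi(\s;\bm)/C(\s)$ is the multiple Dirichlet series whose
$p$-parts are the Chinta--Gunnells sums $\sum_w1\|w$ themselves, with no
normalizing factor.

\end{document}
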